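\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\la}{\lambda}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\LR}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title{The unstable spectrum of Skyrme hedgehogs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the unstable modes of Skyrme hedgehogs under perturbations without symmetry and prove a Weyl law: the Morse index in degree $n$ is asymptotic to an explicit multiple of $n^{3/2}$. We also show that the $\SU(2)$ hedgehog of degree two has exactly six unstable modes, and that the Skyrmion is linearly stable in every compact simple Lie group. No computer assistance is needed.
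\end{abstract}

\maketitle

\section{Introduction}

\noindent The Skyrme model \cite{Sky61} describes baryons as topological solitons of a field with values in a compact Lie group. Skyrme took this group to be $\SU(2)$, and the version with $N$ quark flavors uses $\SU(N)$. We allow any compact, simply connected, simple Lie group $G$. With $J_\alpha=u^{-1}\partial_\alpha u$, the Lagrangian of a field $u:\R^{1,3}\to G$ is
\begin{equation}\label{eq:Lag}
\int_{\R^3}\Big[|J_0|^2+\tfrac14\sum_{i}|[J_0,J_i]|^2\Big]-\int_{\R^3}\Big[\sum_i|J_i|^2+\tfrac14\sum_{i<j}|[J_i,J_j]|^2\Big].
\end{equation}

We identify $\SU(2)$ with the unit quaternions and embed it in $G$ by means of the highest root. The invariant inner product on the Lie algebra $\mf g$ is normalized so that it is the standard one on $\mf{su}(2)=\im\HH=\R^3$. Under the adjoint action of $\SU(2)$ one has the orthogonal splitting
\begin{equation}\label{eq:split}
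\mf g=\im\HH\oplus\HH^d\oplus\mf z,
\end{equation}
where $\SU(2)$ acts by left multiplication on $\HH^d$ and trivially on $\mf z$, see \cite{Wol65}. The number $d+2$ is the dual Coxeter number of $G$. Thus $d=N-2$ for $G=\SU(N)$, and $d=0$ for the original model.

Write $r=|x|$ and $\omega=x/r$. A \emph{hedgehog}, or co-rotational map, is a map of the form $\exp(F(r)\omega)$. Its static energy is $4\pi E(F)$, where
\[ E(F)=\int_0^\infty(\mf e_2+\mf e_4)\d r,\qquad \mf e_2=r^2F'^2+2\sin^2F,\qquad \mf e_4=2F'^2\sin^2F+\frac{\sin^4F}{r^2}. \]
For each $n\geq1$, the functional $E$ has a minimizer $F_n$ subject to $F(0)=0$ and $F(\infty)=n\pi$ \cite{KapLad83}. There is no other critical point with these boundary values \cite{McLTro91,Jeo26}. The map $U_n=\exp(F_n\omega)$ is a static solution of degree $n$, and $U_1$ is the \emph{Skyrmion}.

\subsection{The spectrum of the linearized operator}
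Insert $u=U_n^{1/2}e^{\eta}U_n^{1/2}$ into \eqref{eq:Lag}, where $U_n^{1/2}=\exp(F_n\omega/2)$ and $\eta$ is an arbitrary $\mf g$-valued function. The part that is quadratic in $\eta$ has the form $K(\eta_t)-Q(\eta)$, and the linearized equation reads
\[ \eta_{tt}+\mc A_n\eta=0. \]
Here $\mc A_n$ is the self-adjoint operator associated with $Q$ on $L^2(\R^3;\mf g)$, equipped with the norm $K^{1/2}$. An eigenvalue $-\gamma^2<0$ yields a solution that grows like $e^{\gamma t}$. For $\gamma\geq0$ we denote by $\nu_n(\gamma)$ the number of eigenvalues below $-\gamma^2$, counted with multiplicity. In particular, $\nu_n:=\nu_n(0)$ is the Morse index of $U_n$.

Creek, Donninger, Schlag, and Snelson \cite{CDSS} proved, with computer assistance, that the restriction of $\mc A_1$ to co-rotational perturbations has no eigenvalues. We study the whole operator, for every $n$ and every $G$. To state the result, set
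\[ \Lambda(r):=\frac1\pi\int_0^\pi\sqrt{r^2+2\sin^2f}\d f,\qquad I:=\pi\Big(\int_0^\infty\frac{\mathrm dr}{\Lambda(r)^2}\Big)^{-1}. \]

\begin{theorem}\label{thm:main}
The operator $\mc A_n$ has no positive eigenvalues. Its negative spectrum consists of finitely many eigenvalues, and
\begin{equation}\label{eq:lower}
\nu_n\geq(6+4d)(n-1).
\end{equation}
Furthermore, the following holds.
\begin{enumerate}
\item For every $G$ and every $\gamma\geq0$,
\[ \lim_{n\to\infty}\frac{\nu_n(\gamma)}{(In)^{3/2}}=\frac{4+2\sqrt2\,d}{3\pi}\int_0^\infty\frac{[1-\gamma^2(1+\rho^4)]_+^{3/2}}{1+\rho^4}\d\rho. \]
In particular, $\nu_n\sim\frac13(d+\sqrt2)(In)^{3/2}$.
\item For $G=\SU(2)$ we have $\nu_2=6$ and $\dim\ker\mc A_2=6$.
\item For every $G$ we have $\nu_1=0$ and $\dim\ker\mc A_1=6+4d$. Thus the Skyrmion is linearly stable under all $G$-valued perturbations.
\end{enumerate}
The kernels in (2) and (3) are generated by symmetries of the model.
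\end{theorem}

A configuration of $n$ distant Skyrmions has $(6+4d)n$ parameters, of which $6+4d$ correspond to the zero modes of the hedgehog. This explains the right-hand side of \eqref{eq:lower}. By part (1), such a parameter count misses almost all unstable modes when $n$ is large. Most of them come from the region $r\simeq\sqrt n$, where $F_n'\simeq1$.

We do not determine the exact value of $\nu_n$ outside the cases (2) and (3). We also leave open the conjecture that $U_1$ minimizes the energy among all maps of degree one.

\subsection{Related work}
In the co-rotational class, Jeong \cite{Jeo26} recently proved that every finite-energy solution scatters to the hedgehog of the same degree. Thus all the instabilities counted here break the symmetry. It is known that $U_n$ is not an energy minimizer for $n\geq2$, see \cite{EstLio88}.

The six unstable modes of $U_2$ underlie Manton's proposal \cite{Man88} to model two-Skyrmion dynamics on a twelve-dimensional unstable manifold, see also \cite{AtiMan93}. They were found numerically on the three-sphere \cite{WirBan90} and, with a pion mass, on a lattice \cite{WaiWam95}. We know of no earlier proof that there are exactly six, nor of any earlier asymptotic formula for $\nu_n$.

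The partial wave decompositions used below are familiar from meson--Skyrmion scattering, see \cite{MatKar85} for $\im\HH$ and \cite{CalKle85} for $\HH$. Treating the lowest partial waves by means of symmetries and the others by comparison is a standard strategy for vortices \cite{Mir95}. Our treatment of the co-rotational sector is an infinitesimal version of the convexity argument in \cite{Jeo26}.

\subsection{Outline of the proof}
We use no approximation to $F_n$. The main steps are as follows.
\begin{itemize}
\item We split $Q$ into one-dimensional quadratic forms with at most two components.
\item In the lowest partial waves, the symmetries provide all solutions that are regular at the origin. Their conjugate points can be counted exactly, which gives \eqref{eq:lower}.
\item In the higher partial waves, we eliminate one component by completing squares. For $n=1$ the remaining scalar forms are positive by an algebraic inequality. For $n=2$ we also use a virial bound on the profile and a Hardy inequality.
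\item For large $n$ we average the profile equation and find $F_n'\sim In/r^2$ for $r\simeq\sqrt n$. Dirichlet--Neumann bracketing then yields the Weyl law.
\end{itemize}

\subsection{Notation}
We write $F=F_n$ and
\[ s=\sin F,\quad c=\cos F,\quad \la=F',\quad \mu=\frac sr,\quad w=r^2+2s^2,\quad z=\frac{r^2}{w}=\frac1{1+2\mu^2}. \]
Note that $2z\mu^2=1-z$. The Euler--Lagrange equation of $E$ and the definition of $\mu$ give
\begin{equation}\label{eq:ode}
r\la'=2z\big[-\la+c\mu(1+\mu^2-\la^2)\big],\qquad r\mu'=c\la-\mu.
\end{equation}
An integral without limits is taken over $(0,\infty)$ with respect to $\mathrm dr$. The space $X$ is the completion of $C_c^\infty(0,\infty)$, scalar or vector-valued, in the norm $(\int r^2|f'|^2+|f|^2)^{1/2}$. For a quadratic form $q$, we denote by $\ind q$ the maximal dimension of a subspace of $C_c^\infty(0,\infty)$ on which $q$ is negative definite. We call $q$ \emph{positive} if $q>0$ on $X\setminus\{0\}$. Constants $C$ are independent of $n$ and of the partial wave.

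\section{Preliminary transformations}

\subsection{The second variation}
Let $e_1=\omega,e_2,e_3$ be a positively oriented orthonormal frame, and set $\la_1=\la$, $\la_2=\la_3=\mu$, and $T_i=\frac12\ad e_i$. For $p\in\{2,3\}$ let $\partial_p$ be the derivative along $e_p$ on the unit sphere. Define
\[ D_1=\partial_r,\qquad rD_p=\partial_p-\tfrac12(1-c)\ad(\omega\times e_p). \]
After conjugation by $e^{\eta/2}U_n^{1/2}$, the current of $u=U_n^{1/2}e^\eta U_n^{1/2}$ in the direction $e_i$ equals
\[ \la_ie_i+D_i\eta+\tfrac18[\eta,[\eta,\la_ie_i]] \]
up to cubic terms. Since $[e_i,e_j]=2e_k$ for cyclic $(i,j,k)$, we obtain
\begin{equation}\label{eq:Q}
\begin{split}
Q(\eta)&=\int_{\R^3}\sum_{\mathrm{cyclic}}\Big[|D_i\eta|^2+|\la_iT_iD_j\eta-\la_jT_jD_i\eta|^2\\
&\qquad\qquad\qquad+2\la_i\la_j\LR{T_kD_i\eta,D_j\eta}-\la_i^2(1+\la_j^2+\la_k^2)|T_i\eta|^2\Big],\\
K(\eta)&=\int_{\R^3}\Big[|\eta|^2+\sum_i\la_i^2|T_i\eta|^2\Big].
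\end{split}
\end{equation}
By the asymptotics \eqref{eq:asym} below, the Cartesian coefficients of $Q$ are bounded and the leading ones are uniformly continuous. As $T_k$ is skew, the principal symbol is at least that of $-\Delta$. G\aa rding's inequality shows that $Q$ is closed and bounded below on $H^1(\R^3;\mf g)$. This defines $\mc A_n$.

Both forms respect the splitting \eqref{eq:split}. On $\mf z$ we have $\mc A_n=-\Delta$, so only the other two summands need to be considered.

\subsection{Perturbations with values in $\im\HH$}
Let $Y$ be a real normalized spherical harmonic of degree $\ell$, let $L=\ell(\ell+1)$, and denote by $\nabla$ the covariant derivative on $\S^2$. We write
\begin{equation}\label{eq:vsh}
\eta=a(r)Y\omega+L^{-1}\beta(r)\nabla Y+L^{-1/2}m(r)\,\omega\times\nabla Y,
\end{equation}
where only the first term is present if $\ell=0$.

\begin{lemma}\label{lem:triplet}
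Orthogonal harmonics decouple. For $\ell=0$ we have $Q(\eta)=\mc R(a)$, and for $\ell\geq1$ we have $Q(\eta)=\mc E_\ell(a,\beta)+\mc M_\ell(m)$. With $\varphi=\sqrt w\,a$, these forms are
\begin{align*}
\mc R(a)&=\int\varphi'^2+P_0\frac{\varphi^2}{r^2},\\
\mc M_\ell(m)&=\int(r^2+s^2)m'^2+\big[W+(L-2)(1+\la^2)\big]m^2,\\
\mc E_\ell(a,\beta)&=\frac{\mc M_\ell(\beta)}{L}+\int\varphi'^2+P_L\frac{\varphi^2}{r^2}-2\beta\Big(\sqrt z\la\mu\varphi'+N\frac\varphi r\Big)+\mu^2\beta^2,
\end{align*}
where
\begin{gather*}
P_L=2-(3+z^2)s^2+\tfrac12L(1+z),\qquad N=z^{3/2}\la\mu+\frac{c(3+z^2)}{2\sqrt z},\\
W=\frac{c^2(1+z)^2}{2z}+2zc\la\mu+\big[(1-z)c^2-s^2-r^2\big]\la^2.
\end{gather*}
Furthermore, $K(\eta)=\int\varphi^2+(r^2+s^2+r^2\la^2)(m^2+\beta^2/L)$.
\end{lemma}

\begin{proof}
Here $T_i\eta=e_i\times\eta$. Write $D_i\eta=\sum_jB_{ij}e_j$ and let $B$ be the block $(B_{pq})_{p,q\in\{2,3\}}$. The terms in \eqref{eq:Q} that contain derivatives add up to
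\begin{multline*}
(1+2\mu^2)B_{11}^2+\sum_p\big[(1+\mu^2)(B_{1p}^2+B_{p1}^2)-2\la\mu B_{1p}B_{p1}\big]\\
+(1+\la^2)|B|^2+\mu^2\big[(\tr B)^2+2\det B\big]+4\la\mu B_{11}\tr B.
\end{multline*}
If $\eta=f\omega+v$ with $v$ tangential, then
\[ B_{11}=f_r,\qquad B_{1p}=\partial_rv_p,\qquad rB_{p1}=\partial_pf-cv_p,\qquad rB=\nabla v+cf\,\mathrm{id}. \]
For \eqref{eq:vsh} we have $\operatorname{div}v=-\beta Y$ and $\int_{\S^2}|v|^2=m^2+\beta^2/L$. Bochner's formula gives $\int_{\S^2}|\nabla v|^2=(L-1)\int_{\S^2}|v|^2$ and $2\int_{\S^2}\det\nabla v=\int_{\S^2}|v|^2$. The polarized versions of these identities give the decoupling.

After integration over $\S^2$, the terms in $m$ are
\[ (r^2+s^2)m'^2+2\la sc\,mm'+\big[c^2(1+\mu^2)+(L-1)(1+\la^2)+\mu^2-w\la^2-s^2(1+\la^2+\mu^2)\big]m^2. \]
An integration by parts yields $\mc M_\ell$ with $W=2c^2(1+\mu^2)-(r^2+s^2)\la^2-sc\la'$. By \eqref{eq:ode} this is the stated expression. The terms in $a$ and $\beta$ are $\mc M_\ell(\beta)/L$, the second variation
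\[ \mc R(a)=\int wa'^2+8\la sc\,aa'+\big[2(c^2-s^2)(1+\la^2)+(6c^2-2s^2)\mu^2\big]a^2 \]
of $E$, and
\begin{multline*}
\int L(1+\mu^2)a^2+\mu^2\beta^2-2c(2+\la^2+4\mu^2)a\beta-4\la sa'\beta-2\la sa\beta'\\
=\int L(1+\mu^2)a^2+\mu^2\beta^2-2\beta\big[s(\la a'-\la'a)+2c(1+2\mu^2)a\big].
\end{multline*}
Now substitute $a=\varphi/\sqrt w$. For $\mc R$ this is the transformation in \cite{CDSS}. It uses only \eqref{eq:ode} and produces the potential $2r^{-2}-(3+z^2)\mu^2$. Finally, the identity $(w\la^2)'=-2r\la^2+4sc\la(1+\mu^2)$ turns the last bracket into $\sqrt z\la\mu\varphi'+N\varphi/r$.
\end{proof}

\subsection{Perturbations with values in $\HH$}
Consider the Dirac operator $\mc K=1+\omega\sum_pe_p\partial_p$ on $L^2(\S^2;\HH)$. It satisfies $\mc K(\mc K-1)=-\Delta_{\S^2}$. Its eigenvalues are the nonzero integers $\kappa$, with real multiplicity $4|\kappa|$. The eigenfunctions for $\kappa=1$ and $\kappa=-1$ are $v$ and $\omega v$, respectively, with $v\in\HH$ constant.

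\begin{lemma}\label{lem:doublet}
Orthogonal eigenfunctions of $\mc K$ decouple. If $\eta=a(r)\Psi(\omega)$, where $\Psi$ is normalized and $\mc K\Psi=\kappa\Psi$, then $K(\eta)=\int(r^2+\frac12s^2+\frac14r^2\la^2)a^2$, and $Q(\eta)$ equals
\[ \mc D_\kappa(a)=\int(r^2+\tfrac12s^2)(a'^2-\tfrac14\la^2a^2)+\big[(c-\kappa)\Theta+(\kappa^2-1)\Xi\big]a^2, \]
where $\Xi=1+\frac14(\la^2+\mu^2)$ and $\Theta=c(1+\mu^2-\frac12\la^2)-\frac34s\la'$. Furthermore, $|\Theta|<3\Xi$.
\end{lemma}

\begin{proof}
Here $T_i\eta=\frac12e_i\eta$, and the terms in \eqref{eq:Q} that contain derivatives are
\[ \sum_{\mathrm{cyclic}}\Big[\big(1+\tfrac14\la_j^2+\tfrac14\la_k^2\big)|D_i\eta|^2+\tfrac32\la_i\la_j\LR{e_kD_i\eta,D_j\eta}\Big]. \]
From $rD_p=\partial_p-\frac12(1-c)\omega e_p$ we get $r(e_2D_3-e_3D_2)=c-\mc K$ and
\begin{align*}
r^2\int_{\S^2}\big(|D_2\Psi|^2+|D_3\Psi|^2\big)&=\tfrac12\big[(c-\kappa)^2+\kappa^2-1\big],\\
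r^2\int_{\S^2}\LR{e_1D_2\Psi,D_3\Psi}&=\tfrac14\big[(c-\kappa)^2-\kappa^2+1\big].
\end{align*}
The second formula follows from the first by expanding $|e_2D_3\Psi-e_3D_2\Psi|^2$. All angular operators that occur are polynomials in $\mc K$, which gives the decoupling. We find
\begin{multline*}
Q(\eta)=\int(r^2+\tfrac12s^2)a'^2+\tfrac32\la s(c-\kappa)aa'+\Big[\tfrac18(c-\kappa)^2(4+\la^2+4\mu^2)\\
+\tfrac18(\kappa^2-1)(4+\la^2-2\mu^2)-\tfrac14w\la^2-\tfrac12s^2(1+\la^2+\mu^2)\Big]a^2.
\end{multline*}
Integrate by parts and use $(c-\kappa)^2=2c(c-\kappa)+\kappa^2-1+s^2$ to obtain $\mc D_\kappa$. By \eqref{eq:ode},
\[ \Theta=z\big[c(1+\mu^2)(1+\tfrac12\mu^2)-\tfrac12c(1-\mu^2)\la^2+\tfrac32\la\mu\big]. \]
Since $\frac32z|\la\mu|\leq|\la|\leq1+\frac14\la^2$, we have $|\Theta|\leq2+\frac12\mu^2+\frac34\la^2<3\Xi$.
\end{proof}

The forms $\mc R,\mc M_\ell,\mc E_\ell,\mc D_\kappa$ are bounded on $X$, so inequalities between them need only be checked on $C_c^\infty(0,\infty)$. Finite sums of partial waves with such coefficients are dense in $H^1$. Hence the index of $Q$ is
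\begin{equation}\label{eq:sum}
\ind\mc R+\sum_{\ell\geq1}(2\ell+1)(\ind\mc M_\ell+\ind\mc E_\ell)+4d\sum_{\kappa\neq0}|\kappa|\ind\mc D_\kappa,
\end{equation}
and the analogous formula holds for $Q+\gamma^2K$.

\section{Estimates for the profile}

\noindent Define
\[ \Pi:=w\la^2-2s^2-\frac{s^4}{r^2}. \]
We use the following results of McLeod and Troy \cite{McLTro91}, which are stated in this normalization in \cite[Section 2]{Jeo26}. One has $\la>0$ and $\Pi>0$ on $(0,\infty)$, and there are $\alpha_0,\alpha_\infty>0$ such that
\begin{equation}\label{eq:asym}
\begin{aligned}
F&=\alpha_0r+O(r^3),&\la&=\alpha_0+O(r^2)&&(r\to0),\\
n\pi-F&\sim\alpha_\infty r^{-2},&\la&\sim2\alpha_\infty r^{-3}&&(r\to\infty).
\end{aligned}
\end{equation}
From \eqref{eq:ode} we obtain
\begin{equation}\label{eq:Pi}
\Pi'=-2r(\la^2-\mu^4)=-\frac{2r}{w}\Big(\Pi+2s^2-\frac{2s^6}{r^4}\Big),\qquad(r\Pi)'=\mf e_4-\mf e_2.
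\end{equation}

\subsection{Pointwise estimates}

\begin{lemma}\label{lem:mu}
We have $\la>|\mu|$ on $(0,\infty)$. The function $\mu'$ has exactly $n-1$ zeros in $(0,\infty)$, and they are simple.
\end{lemma}

\begin{proof}
Set $\Delta=\la^2-\mu^2$ and $p=\Pi/r^2$. Then
\[ p=(1+2\mu^2)\Delta+\mu^4-\mu^2>0,\qquad rp'=-4(1+\mu^2)\Delta. \]
By \eqref{eq:asym}, $\Delta(0)=0$ and $\Delta>0$ for large $r$. Suppose that $\Delta$ has a largest zero $r_1>0$. There $p>0$ forces $\mu^2>1$, and \eqref{eq:ode} gives $r\Delta'=2(1-2z)(\mu^2-c\la\mu)>0$. Hence $\Delta<0$ on an interval $(r_0,r_1)$ with $r_0\geq0$ and $\Delta(r_0)=0$. On this interval $p$ increases and $\mu^2$ decreases. This is impossible, because $p=\mu^4-\mu^2$ and $\mu^2>1$ at both endpoints. Thus $\Delta>0$.

It follows that $p$ decreases. Hence $\alpha_0^4-\alpha_0^2=p(0)>\max\{0,\mu^4-\mu^2\}$, and so $|\mu(r)|<\alpha_0=\mu(0)$ for $r>0$. At a zero of $\mu'$ we have $\mu=c\la\neq0$, and \eqref{eq:ode} yields
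\[ r^2\mu''=-\mu\big[r^2\la^2+(1+z)s^2\big]. \]
Every critical point of $\mu$ is therefore a nondegenerate local maximum of $|\mu|$. The $n-1$ zeros of $\mu$ divide $(0,\infty)$ into $n$ intervals. The first contains no critical point, since $|\mu|$ is maximal at $0$ and has no local minimum there. Each of the others contains exactly one, since $\mu$ tends to zero at both of its ends.
\end{proof}

\begin{lemma}\label{lem:Pi}
For all $r>0$,
\begin{equation}\label{eq:virial}
4(r\Pi)^2+(3\pi n)^2\leq E(F)^2\leq Cn^4.
\end{equation}
On $[1,\infty)$, the function $(r^2+2)\Pi$ is nonincreasing, $r^2(\Pi+2)$ is nondecreasing, and
\begin{equation}\label{eq:labound}
r^2\la^2\leq\Pi+3\leq Cn^2r^{-2}+3.
\end{equation}
\end{lemma}

\begin{proof}
Since $r\Pi$ vanishes at $0$ and at $\infty$, Eq.~\eqref{eq:Pi} gives $2r\Pi\leq\int|\mf e_4-\mf e_2|$. By Cauchy--Schwarz, $\mf e_2\mf e_4\geq(3s^2\la)^2$, so that
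\[ \mf e_2+\mf e_4\geq\sqrt{(\mf e_4-\mf e_2)^2+(6s^2\la)^2}. \]
Minkowski's inequality and $\int6s^2\la=3\pi n$ yield the first bound in \eqref{eq:virial}. The second follows by comparing $F$ with $n\pi\min\{r,1\}$.

For $r\geq1$, Eq.~\eqref{eq:Pi} implies $-\frac2r(\Pi+2)\leq\Pi'\leq-\frac{2r}{r^2+2}\Pi$. This proves the monotonicity statements, and \eqref{eq:labound} follows.
\end{proof}

\begin{corollary}\label{cor:two}
If $n=2$, then $\Pi\leq16/r$ for all $r>0$, and $\Pi\leq48/(r^2+2)$ for $r\geq1$.
\end{corollary}

\begin{proof}
We compare $F$ with the dilates of $\tilde F=4\arctan(r^{3/2})$. With $t=\log r$ and $S=\cosh^{-2}(3t/2)$, we have $\tilde F_t^2=9S$ and $\sin^2\tilde F=4S(1-S)$. The integrals $b_k=\int_\R e^{\pm t}S^k\d t$ satisfy
\[ b_1=\frac{8\pi}{9\sqrt3},\qquad b_{k+1}=\frac{4k^2-4/9}{2k(2k+1)}\,b_k. \]
Thus the two parts of $E(\tilde F)$ are
\[ E_2=17b_1-8b_2=\tfrac{331}{27}b_1,\qquad E_4=88b_2-104b_3+16b_4=\tfrac{68608}{6561}b_1. \]
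Optimizing the scale gives $\frac14E(F)^2\leq E_2E_4<334$. By \eqref{eq:virial}, $(r\Pi)^2<334-9\pi^2<16^2$. The second claim follows from the monotonicity of $(r^2+2)\Pi$.
\end{proof}

\subsection{Asymptotics for large degree}

\begin{proposition}\label{prop:large}
Let $\varepsilon\in(0,1)$. As $n\to\infty$, we have $r^2\la/n\to I$ uniformly for $\varepsilon\sqrt n\leq r\leq\sqrt n/\varepsilon$.
\end{proposition}

\begin{proof}
Set $h_n=\sqrt\Pi/n$. On compact subsets of $(0,\infty)$, the sequence $h_n$ is bounded by \eqref{eq:virial}, and
\begin{equation}\label{eq:hn}
\sqrt w\,\la/n=h_n+O(n^{-1}),\qquad(h_n^2)'=-\frac{2r}{w}h_n^2+O(n^{-2}).
\end{equation}
Along a subsequence, $h_n\to h$ locally uniformly and $\la/n\rightharpoonup v$ weakly-$*$ in $L^\infty_{\mathrm{loc}}$, with $0\leq v\leq h/r$. Since $|(h^2)'|\leq2h^2/r$, either $h\equiv0$ or $h>0$ everywhere.

For $\delta>0$, Cauchy--Schwarz gives
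\[ \Big(\int_0^{F(\delta)}|\sin f|\d f\Big)^2\leq\delta E(F),\qquad\big(n\pi-F(1/\delta)\big)^2\leq\delta E(F). \]
Hence the integral of $\la/n$ outside $[\delta,1/\delta]$ is at most $C\sqrt\delta+\pi/n$. It follows that $\int v=\pi$, and in particular $h>0$.

Let $\Phi(r,f)$ be smooth and $\pi$-periodic in $f$, with mean value $\bar\Phi(r)$. Then
\[ \Phi(r,F)\la/n\rightharpoonup\bar\Phi v. \]
Indeed, $\Phi-\bar\Phi=\partial_f\tilde\Phi$ with $\tilde\Phi$ periodic, so $(\Phi-\bar\Phi)\la=[\tilde\Phi(r,F)]'-(\partial_r\tilde\Phi)(r,F)$ is bounded in the sense of distributions. We apply this to $\Phi=\sqrt{r^2+2\sin^2f}$ and to $\partial_r\Phi$. By \eqref{eq:hn} we have $h_n'=-(r/\sqrt w)\la/n+o(1)$, and therefore
\[ h=\Lambda v,\qquad h'=-\Lambda'v. \]
Thus $\Lambda h=\Lambda^2v$ is constant, and $\int v=\pi$ shows that the constant is $I$. Consequently, the whole sequence $h_n$ converges to $I/\Lambda$.

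For $1\leq R\leq r$, Lemma \ref{lem:Pi} yields
\[ R^2\Pi(R)-2r^2\leq r^2\Pi(r)\leq(R^2+2)\Pi(R). \]
Divide by $n^2$, let $n\to\infty$, and then let $R\to\infty$. Since $\Lambda(R)/R\to1$, we obtain $r^2\Pi/n^2\to I^2$ uniformly in the stated range. The claim follows from $r^4\la^2=zr^2(\Pi+O(1))$.
\end{proof}

\section{Analysis of the partial waves}

\subsection{The lowest partial waves}

\begin{proposition}\label{prop:radial}
The form $\mc R$ is positive for every $n$.
\end{proposition}

\begin{proof}
Write the profile equation as $\mc N_2(F)+\mc N_4(F)=0$, where $\mc N_2(F)=-(r^2F')'+\sin2F$ comes from $\mf e_2$ and $\mc N_4$ from $\mf e_4$. Let $\mc L$ be its linearization, so that $\mc R(a)=\int a\mc La$. Differentiating along the dilates of $F$ gives
\[ \mc L(r\la)=2\mc N_4(F)=2\big[(r^2\la)'-2sc\big]. \]
Thus $r\la\,\mc L(r\la)=(r^3\la^2-2rs^2)'+r^2\la^2+2s^2$. For $a=r\la\zeta$ we obtain
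\[ \mc R(a)=\int w\la^2(r\zeta')^2-2(r^2\la^2-2s^2)r\zeta'\zeta+(r^2\la^2+2s^2)\zeta^2\geq\int2s^2\zeta^2, \]
because $w\geq r^2$ and $|r^2\la^2-2s^2|\leq r^2\la^2$ by Lemma \ref{lem:mu}.
\end{proof}

\begin{proposition}\label{prop:low}
For every $n$,
\[ \ind\mc M_1=\ind\mc E_1=\ind(\mc D_1\oplus\mc D_{-1})=n-1. \]
Each of these three forms has a one-dimensional kernel in $X$. It is generated by a symmetry, and the corresponding fields belong to $H^1$.
\end{proposition}

\begin{proof}
The model is invariant under left and right multiplication and under translations. Hence the fields
\[ \exp(\pm FT_1)v\quad(v\in\mf g),\qquad\la(v\cdot\omega)\omega+\mu\nabla(v\cdot\omega)\quad(v\in\R^3) \]
solve the static linearized equation. For $v\in\im\HH$, the first of these equals $(v\cdot\omega)\omega+c\nabla(v\cdot\omega)\pm s\,\omega\times v$. For $v\in\HH$, it equals $\cos(F/2)v\pm\sin(F/2)\omega v$. We read off the solutions
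\[ \mc M_1:\ s,\qquad\mc E_1:\ (1,2c),\ (\la,2\mu),\qquad\mc D_1:\ \cos\tfrac F2,\qquad\mc D_{-1}:\ \sin\tfrac F2. \]
By \eqref{eq:ode} and \eqref{eq:asym}, they satisfy the condition at the origin in Lemma \ref{lem:conj}.

The function $s=2\cos\frac F2\sin\frac F2$ has $n-1$ zeros in $(0,\infty)$, all simple. By Lemma \ref{lem:mu}, the same holds for the determinant $2(\mu-c\la)=-2r\mu'$ of the two solutions for $\mc E_1$. Lemma \ref{lem:conj} gives the indices. It also shows that the kernels are spanned by $s$, by $(\la,2\mu)$, and by whichever of $\cos\frac F2$ and $\sin\frac F2$ vanishes at infinity. These functions and their derivatives are $O(r^{-2})$ at infinity.
\end{proof}

\subsection{The higher partial waves}
Let $\ell\geq2$, so that $L\geq6$. Then $P_L\geq\frac12L-1\geq\frac13L$. In particular, $\mc E_\ell(a,0)>0$ for $a\neq0$. Completing the squares in $\varphi'$ and $\varphi/r$ gives
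\begin{equation}\label{eq:elim}
L\mc E_\ell(a,\beta)\geq\mc M_\ell(\beta)+L\int\Big(\mu^2-z\la^2\mu^2-\frac{N^2}{P_L}\Big)\beta^2.
\end{equation}
Since $L-2\geq\frac23L$ and $P_L\geq P_6$, we obtain
\begin{equation}\label{eq:compare}
L\mc E_\ell(a,\beta)\geq\mc M_1(\beta)+\frac L6\int\Omega\beta^2,\qquad\mc M_\ell(m)\geq\mc M_1(m)+4\int(1+\la^2)m^2,
\end{equation}
where
\[ \Omega:=4(1+\la^2)+6\Big(\mu^2-z\la^2\mu^2-\frac{N^2}{P_6}\Big)=1+\frac3z+(1+3z)\la^2-\frac{6N^2}{P_6}. \]

\begin{lemma}\label{lem:Omega}
Set $\xi=r^2/(r^2+2)$ and
\[ Z:=\tfrac{10}3s^2+(2+\tfrac23\xi)c^2-(r^2\xi-c^2)\la^2. \]
For every $n$ we have $\Omega\geq\frac12$, $W+\Omega\geq Z$, and $W+4(1+\la^2)\geq Z$.
\end{lemma}

\begin{proof}
Write $N=N_1+N_2$ with $N_1=z^{3/2}\la\mu$, and note that
\[ P_6=3z(1-z)+(3+z^2)c^2+2(1+z^2)\leq8. \]
We apply Cauchy--Schwarz, pairing these three summands with $|N_1|$, $\frac13|N_2|$, and $\frac23|N_2|$. Since $(3+z^2)^2\leq(1+z^2)(9-z^2)$, this gives
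\[ \frac{6(|N_1|+|N_2|)^2}{P_6}\leq z\la^2+\frac{3+z^2}{6z}+\frac{c^2(9-z^2)}{3z}. \]
If $c\mu<0$, then $6N^2/P_6$ is smaller than the left-hand side by $24|N_1N_2|/P_6\geq2z|c\la\mu|$. Hence, for either sign of $c\mu$,
\begin{equation}\label{eq:Omega0}
\min\{\Omega,\Omega+2zc\la\mu\}\geq(1+2z)\la^2+1+\frac5{2z}-\frac z6-c^2\Big(\frac3z-\frac z3\Big).
\end{equation}
By Lemma \ref{lem:mu}, the right-hand side is at least $\mu^2+1-\frac1{2z}=\frac12$.

Adding the remaining terms of $W$ to \eqref{eq:Omega0}, we find
\[ W+\Omega\geq\Big(1+\frac5{2z}-\frac z6\Big)s^2+\Big(2+\frac23z\Big)c^2+(2z+c^2-r^2)\la^2\geq Z, \]
because $\xi\leq z\leq1$ and $r^2-2\xi=r^2\xi$. Finally,
\[ 2zc\la\mu+(1-z)c^2\la^2=2z\big[c\la\mu+(c\la\mu)^2\big]\geq-\tfrac12, \]
so that $W+4(1+\la^2)\geq\frac72+(3+c^2-r^2)\la^2\geq Z$.
\end{proof}

\begin{corollary}\label{cor:high}
For $\ell\geq2$ and $|\kappa|\geq2$, each of the forms $\mc M_\ell$, $\mc E_\ell$, $\mc D_\kappa$ has index at most $n-1$. If $n=1$, they are positive.
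\end{corollary}

\begin{proof}
For $\mc M_\ell$ and $\mc E_\ell$, combine \eqref{eq:compare}, Lemma \ref{lem:Omega}, and Proposition \ref{prop:low}. Here we use that $(a,\beta)\mapsto\beta$ is injective on any subspace on which $\mc E_\ell\leq0$. For $k\geq2$ we have
\[ \mc D_{\pm k}(a)-\mc D_{\pm1}(a)=(k-1)\int\big[(k+1)\Xi\mp\Theta\big]a^2, \]
and the bracket is positive by Lemma \ref{lem:doublet}.
\end{proof}

\subsection{The hedgehog of degree two}

\begin{proposition}\label{prop:two}
If $n=2$, then $\mc M_\ell$ and $\mc E_\ell$ are positive for all $\ell\geq2$.
\end{proposition}

\begin{proof}
By \eqref{eq:compare} and Lemma \ref{lem:Omega}, it suffices to show that $\int r^2m'^2+Zm^2$ is positive. Expanding $\int(rm'-gm)^2\geq0$ with $g=\frac12-2\xi^2$ gives the Hardy inequality
\[ \int r^2m'^2\geq\int\Upsilon m^2,\qquad\Upsilon:=-g-rg'-g^2=-\tfrac34+12\xi^2-8\xi^3-4\xi^4. \]
We claim that $Z+\Upsilon>0$. From
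\[ r^2\xi\la^2=\xi^2\big(\Pi+2s^2+s^4r^{-2}+2c^2\la^2\big) \]
and $\xi^2r^{-2}=\frac12\xi(1-\xi)$, we get $Z+\Upsilon\geq s^2Z_1+c^2Z_0$, where
\begin{align*}
Z_1&=\tfrac{10}3+\Upsilon-\xi^2\Pi-2\xi^2-\tfrac12\xi(1-\xi),\\
Z_0&=2+\tfrac23\xi+\Upsilon-\xi^2\Pi-(2\xi^2-1)\la^2.
\end{align*}

If $r\leq1$, then $\xi\leq\frac13$, and Corollary \ref{cor:two} gives $\xi^2\Pi\leq\frac{16}3\xi$. Hence both $Z_0$ and $Z_1$ are at least $\frac54-\frac{16}3\xi+8\xi^2$, which is positive.

Now let $r\geq1$. Then $\frac13\leq\xi<1$ and $\Pi\leq24(1-\xi)$. With $\delta=\xi-\frac34$ we obtain
\begin{align*}
Z_1&\geq\tfrac{31}{12}-\tfrac12\xi-\tfrac{27}2\xi^2+16\xi^3-4\xi^4\\
&=\tfrac{19}{192}-\tfrac12\delta+\delta^2(9+4\delta-4\delta^2)\geq\tfrac{19}{192}-\tfrac12\delta+6\delta^2>0.
\end{align*}
With $\theta=\xi-\frac12$ we obtain
\[ Z_0+(2\xi^2-1)\la^2\geq\tfrac54+\tfrac23\xi-12\xi^2+16\xi^3-4\xi^4=\tfrac13-\tfrac43\theta+\theta^2(6+8\theta-4\theta^2). \]
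The last bracket is at least $4$, so the right-hand side is positive. This settles the case $2\xi^2\leq1$.

If $2\xi^2>1$, then $\theta>\frac15$, the bracket is at least $7$, and the right-hand side is at least $\frac13$. On the other hand, with $y=r^2+2$ we have $2\xi^2-1\leq r^2(y-6)/y^2$. By \eqref{eq:labound} and Corollary \ref{cor:two},
\[ (2\xi^2-1)\la^2\leq\frac{y-6}{y^2}\Big(\frac{48}y+3\Big)\leq\frac{48}{243}+\frac3{24}<\frac13. \]
Thus $Z_0>0$ in this case as well.
\end{proof}

\section{Counting the unstable modes}

\subsection{The Weyl law}
Fix $\gamma\geq0$. In this subsection, constants may depend on $\gamma$. Consider one of the four families $(\mc M_j)$, $(\mc E_j)$, $(\mc D_j)$, $(\mc D_{-j})$, where $j\geq1$. Set $\tau=1$ for the first two and $\tau=\frac12$ for the last two. Let $i_j$ be the index of the $j$-th form after the corresponding part of $\gamma^2K$ has been added.

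\begin{proposition}\label{prop:weyl}
We have $i_j\leq n-1$ for all $j$, and $i_j=0$ for $j>C\sqrt n$. Furthermore,
\[ \lim_{n\to\infty}(\tau In)^{-3/2}\sum_{j\geq1}ji_j=\frac1{3\pi}\int_0^\infty\frac{[1-\gamma^2(1+\rho^4)]_+^{3/2}}{1+\rho^4}\d\rho,\qquad\sum_{j\geq1}i_j=o(n^{3/2}). \]
\end{proposition}

\begin{proof}
The bound $i_j\leq n-1$ follows from Proposition \ref{prop:low} and Corollary \ref{cor:high}.

We first reduce to scalar forms. Since $|\mu|<\la$, the quantities $|W+r^2\la^2|$, $|\Theta|$, and, for $L\geq6$, $LN^2/P_L$ are bounded by $C(1+\la^2)$. Also, $\mu^2\leq r^{-2}$ and $z\mu^2\leq\min\{\frac12,r^{-2}\}$. For $j\geq2$, Lemmas \ref{lem:triplet} and \ref{lem:doublet} therefore give
\[ \ind q^+\leq i_j\leq\ind q^-,\qquad q^\pm(m)=\int Am'^2+V^\pm m^2, \]
where $A=r^2+\tau s^2$ and
\begin{gather*}
V^\pm=(1+\tau^2\la^2)(j^2b^\pm+\gamma^2r^2)-\tau^2r^2\la^2\pm Cj(1+\la^2),\\
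b^+=1+r^{-2},\qquad b^-=\max\{\tfrac12,1-r^{-2}\}.
\end{gather*}
For $\mc E_j$, the first inequality comes from restricting to $a=0$, and the second from \eqref{eq:elim}.

Next, we prove uniform bounds. There is a $j_0\geq4$, independent of $n$, such that
\[ V^-\geq\tfrac1{16}j^2(1+\la^2)-r^2\la^2\qquad(j\geq j_0). \]
Thus $V^->0$ for $r\leq j/4$. For $r\geq j/4$, after increasing $j_0$, Eq.~\eqref{eq:labound} gives $V^-\geq\frac1{32}j^2-Cn^2r^{-2}$. Consequently,
\begin{equation}\label{eq:support}
V^+\geq V^->0\quad\text{outside }[j/4,Cn/j].
\end{equation}
In particular, $i_j=0$ for $j>C\sqrt n$. In the variable $t=1/r$ we have
\[ q^-(m)\geq\int_0^{4/j}(m_t^2-Cn^2m^2)\d t, \]
so that $i_j\leq1+Cn/j$. Together with $i_j\leq n-1$ for $j<j_0$, this gives
\begin{equation}\label{eq:dominate}
ji_j\leq Cn\quad\text{for all }j.
\end{equation}
It follows that $\sum_ji_j=O(n\log n)$.

Finally, we pass to the limit. Set $M=\tau In$, $r=\sqrt M\rho$, and $j=\lceil y\sqrt M\rceil$, with $y>0$ fixed. By Proposition \ref{prop:large}, locally uniformly in $\rho>0$,
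\[ \tau\la\to\rho^{-2},\qquad\frac AM\to\rho^2,\qquad\frac{V^\pm}M\to V_y(\rho):=(1+\rho^{-4})(y^2+\gamma^2\rho^2)-\rho^{-2}. \]
In these variables,
\[ M^{-1/2}q^\pm(m)=\int_0^\infty\Big(\frac AMm_\rho^2+M\cdot\frac{V^\pm}Mm^2\Big)\d\rho. \]
By \eqref{eq:support}, the potentials are positive outside a compact $\rho$-interval that does not depend on $n$. Divide this interval into short pieces, bound the coefficients by constants on each piece, and impose Dirichlet or Neumann conditions at the endpoints. On a piece of length $l$, the form $\int am_\rho^2-Mvm^2$ with constant coefficients has index $\frac l\pi\sqrt{Mv_+/a}+O(1)$ for either boundary condition. Letting $n\to\infty$ and then refining the partition, we obtain
\[ \frac{i_j}{\sqrt M}\to\frac1\pi\int_0^\infty[-V_y(\rho)]_+^{1/2}\,\frac{\mathrm d\rho}\rho. \]

The quantity $M^{-3/2}\sum_jji_j$ is the integral of $ji_j/M$ over $y\in(0,\infty)$. By \eqref{eq:support} and \eqref{eq:dominate}, the integrand is bounded and supported in a fixed bounded interval. Dominated convergence applies, and the claim follows from
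\[ \frac1\rho\int_0^\infty y\,[-V_y(\rho)]_+^{1/2}\d y=\frac{[1-\gamma^2(1+\rho^4)]_+^{3/2}}{3(1+\rho^4)}.\qedhere \]
\end{proof}

\subsection{The point spectrum}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\mc A_n\eta=k^2\eta$ with $k>0$. Let $f$ be the vector of radial coefficients of $\eta$ in one partial wave, and set $v=rf$. By Lemmas \ref{lem:triplet} and \ref{lem:doublet}, together with \eqref{eq:ode} and \eqref{eq:asym},
\[ v''+k^2v=O(r^{-2})(|v|+|v'|)\qquad(r\to\infty). \]
By Gronwall's inequality, $|v'|^2+k^2|v|^2$ has a positive limit unless $v\equiv0$. Since $\eta\in H^1$, all partial waves vanish. Thus there are no positive eigenvalues.

By \eqref{eq:sum} and Propositions \ref{prop:radial} and \ref{prop:weyl}, the index of $Q$ is finite. Hence the negative spectrum consists of finitely many eigenvalues, and $\nu_n(\gamma)$ is the index of $Q+\gamma^2K$. By Propositions \ref{prop:radial} and \ref{prop:low}, the partial waves with $\ell\leq1$ or $|\kappa|=1$ contribute exactly $(6+4d)(n-1)$ negative eigenvalues and $6+4d$ zero modes. This proves \eqref{eq:lower}.

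The remaining partial waves are positive if $n=1$, by Corollary \ref{cor:high}, and also if $n=2$ and $d=0$, by Proposition \ref{prop:two}. This proves (2) and (3).

For (1), insert Proposition \ref{prop:weyl} into the analogue of \eqref{eq:sum} for $Q+\gamma^2K$. The total weight of the four families is $2+2+8d\cdot2^{-3/2}=4+2\sqrt2\,d$. For $\gamma=0$ we use $\int_0^\infty(1+\rho^4)^{-1}\d\rho=\pi/(2\sqrt2)$.
\end{proof}

\appendix

\section{Counting conjugate points}

\noindent The following is a version of the Morse index theorem. We include the proof because both endpoints are singular.

\begin{lemma}\label{lem:conj}
Consider the form
\[ q(f)=\int\LR{Pf',f'}+2\LR{Rf,f'}+\LR{Sf,f} \]
on $X$. Assume that $P,R,S$ are smooth matrix functions, that $P>0$ and $S$ are symmetric, and that $r^{-2}P$, $r^{-1}R$, and $S$ are bounded. Let $Y$ be a square matrix whose columns solve the Euler--Lagrange equation of $q$, with $|Y|+r|Y'|=O(1)$ as $r\to0$. Suppose that $\det Y$ has exactly $k$ zeros in $(0,\infty)$, all simple. Then $\ind q=k$, and the kernel of $q$ consists of those linear combinations of the columns of $Y$ that belong to $X$.
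\end{lemma}

\begin{proof}
The Wronskian $\LR{Pf'+Rf,g}-\LR{f,Pg'+Rg}$ of two solutions is constant. For two columns of $Y$ it is $O(r)$ at the origin, hence zero. So the columns span a Lagrangian subspace of the solution space. If $f\in X$ is a solution, its Wronskian with a column is $O(r^2|f'|+r|f|)$ near the origin. It vanishes because $r|f'|+|f|\in L^2(0,1)$. Thus $f$ lies in the span of the columns, which proves the statement about the kernel.

Let $r_1,\dots,r_k$ be the zeros of $\det Y$. The adjugate of $Y(r_i)$ has rank one. Hence the conditions $\operatorname{adj}Y(r_i)f(r_i)=0$ define a subspace of codimension $k$ in $C_c^\infty(0,\infty)$. On this subspace $\zeta=Y^{-1}f$ is smooth. Since $Y^T(PY'+RY)$ is symmetric, an integration by parts gives
\[ q(f)=\int\LR{PY\zeta',Y\zeta'}\geq0. \]
Thus $\ind q\leq k$.

Conversely, choose $v_i\neq0$ with $Y(r_i)v_i=0$, and set $f_i=\mathbf 1_{(0,r_i)}Yv_i\in X$. For $g\in X$ we have
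\[ q(f_i,g)=\LR{P(r_i)Y'(r_i)v_i,g(r_i)}. \]
Taking $g=f_j$ with $r_j\leq r_i$ shows that $q$ vanishes on the span of the $f_i$. By uniqueness for the initial value problem, $Y'(r_i)v_i\neq0$. We can therefore choose $g_j\in C_c^\infty(0,\infty)$ with $q(f_i,g_j)=\delta_{ij}$. For small $\varepsilon>0$, the form $q$ is negative definite on the span of the $k$ functions $f_i-\varepsilon g_i$. By density, $\ind q\geq k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AtiMan93} M.~F. Atiyah and N.~S. Manton. Geometry and kinematics of two Skyrmions. \emph{Comm. Math. Phys.}, 152:391--422, 1993.

\bibitem{CalKle85} C.~G. Callan and I.~Klebanov. Bound-state approach to strangeness in the Skyrme model. \emph{Nuclear Phys. B}, 262:365--382, 1985.

\bibitem{CDSS} M.~Creek, R.~Donninger, W.~Schlag, and S.~Snelson. Linear stability of the Skyrmion. \emph{Int. Math. Res. Not.}, 2017. arXiv:1603.03662.

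\bibitem{EstLio88} M.~J. Esteban and P.-L. Lions. Skyrmions and symmetry. \emph{Asymptotic Anal.}, 1:187--192, 1988.

\bibitem{Jeo26} U.~Jeong. Stable soliton resolution for the corotational Skyrme model. Preprint, 2026. arXiv:2611.05352.

\bibitem{KapLad83} L.~V. Kapitanski and O.~A. Ladyzhenskaya. On Coleman's principle for finding stationary points of invariant functionals. \emph{Zap. Nauchn. Sem. LOMI}, 127:84--102, 1983.

\bibitem{Man88} N.~S. Manton. Unstable manifolds and soliton dynamics. \emph{Phys. Rev. Lett.}, 60:1916, 1988.

\bibitem{MatKar85} M.~P. Mattis and M.~Karliner. Baryon spectrum of the Skyrme model. \emph{Phys. Rev. D}, 31:2833, 1985.

\bibitem{McLTro91} J.~B. McLeod and W.~C. Troy. The Skyrme model for nucleons under spherical symmetry. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 118:271--288, 1991.

\bibitem{Mir95} P.~Mironescu. On the stability of radial solutions of the Ginzburg--Landau equation. \emph{J. Funct. Anal.}, 130:334--344, 1995.

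\bibitem{Sky61} T.~H.~R. Skyrme. A non-linear field theory. \emph{Proc. Roy. Soc. London Ser. A}, 260:127--138, 1961.

\bibitem{WaiWam95} T.~Waindzoch and J.~Wambach. Stability of the $B=2$ hedgehog in the Skyrme model. arXiv:hep-ph/9509421, 1995.

\bibitem{WirBan90} A.~Wirzba and H.~Bang. The mode spectrum and the stability analysis of Skyrmions on a 3-sphere. \emph{Nuclear Phys. A}, 515:571--598, 1990.

\bibitem{Wol65} J.~A. Wolf. Complex homogeneous contact manifolds and quaternionic symmetric spaces. \emph{J. Math. Mech.}, 14:1033--1047, 1965.

\end{thebibliography}

\end{document}
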